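\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

\title{Backward sketches and cutoff for multicolor systems under Dobrushin's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study particle systems with finitely many colors on arbitrary graphs of bounded degree. We prove that Dobrushin's condition, on the rows and columns of the influence matrix, implies cutoff in total variation. The mixing window has bounded width from every initial configuration. This gives cutoff for the Glauber dynamics of proper $q$-colorings on all graphs of maximum degree $\Delta$ when $q>2\Delta$, and for the Potts and hard-core models in the corresponding ranges. It also gives the optimal constant in the universality theorem of Lubetzky and Sly for the Ising model. The proof turns the extinction of disagreements between coupled copies into a bound on the maximal correlation between past and present, out of equilibrium.
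\end{abstract}

\section{Introduction}

The purpose of this paper is to prove that a particle system satisfying Dobrushin's condition reaches equilibrium abruptly, whatever the geometry of the bounded degree graph on which it lives.

Abrupt convergence, or \emph{cutoff}, means that the total variation distance to the invariant measure falls from nearly $1$ to nearly $0$ during a time interval which is negligible compared with the mixing time. This interval is called the \emph{window}. In our main applications its length is bounded independently of the number of sites and of the initial configuration.

The condition of Dobrushin (1970) says that the total influence received or exerted by a site is less than one. It is the classical criterion for fast mixing, and it contains the bound $q>2\Delta$ of Jerrum (1995) for colorings. A general principle of Peres predicts cutoff for such contractive dynamics; see Levin, Luczak and Peres (2010) and Lubetzky and Sly (2017). Corollary~\ref{cor:graphs} confirms this prediction. The system may be irreversible, non-monotone and inhomogeneous, it may have hard constraints, and the graph may be an expander.

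A related construction is the perfect simulation scheme of Galves, Garcia and L\"ocherbach (2008). They write the generator as a mixture of local updates and trace, backward in time and without colors, the updates which can affect the present. When this black and white sketch is subcritical, a given old update is unlikely to matter. We use their mixture form, and measure by a coupling whether an update matters. Theorem~\ref{theo:main} shows that if an old update rarely matters, and two old updates rarely matter through an interaction, then \emph{all} old updates together explain at most half of the variance of \emph{any} function of the present configuration. This forces a bounded window. Under Dobrushin's condition the disagreements are dominated by a black and white process whose backward sketch is a killed random walk, and this verifies the hypothesis.

Cutoff for the Ising model on tori was proved by Lubetzky and Sly (2013). They extended it in 2014 to general spin systems under a restriction on the growth of the graph, and in 2016 they obtained a bounded window for the Ising model on tori at all temperatures above the critical one. The closest result on general graphs is Lubetzky and Sly (2017). It treats the ferromagnetic Ising model for $\beta<\kappa/\Delta$, where $\kappa$ is a small absolute constant. Their method, information percolation, also follows histories backward in time, but it needs exponential moments of the clusters. We need only two moments, and Corollary~\ref{cor:ising} reaches every $\kappa<1$, which is optimal. Cox, Peres and Steif (2016) treat the noisy voter model. Salez (2024) and Pedrotti and Salez (2025) give cutoff criteria for chains of nonnegative curvature, and Chen, Chen and Zhang (2026) use curvature to prove isoperimetric inequalities under a Dobrushin-type condition. To our knowledge, cutoff was not known in any of the full ranges of Corollary~\ref{cor:graphs}.

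Three ingredients come from elsewhere. Bounding first order Fourier weight by the probability that a variable is needed is the idea of Schramm and Steif (2010), and Lemma~\ref{lem:reveal} is a version of it for couplings. Lemma~\ref{lem:short} and the proof of Corollary~\ref{cor:ising} use the calculus of Bakry and \'Emery (1985). The passage from a variance inequality along the trajectory to a short window, by a $\chi^2$ distance with a moving reference measure, is to our knowledge due to Pedrotti and Salez (2026). Lemma~\ref{lem:odds} is a discrete-time form of it. All three are proved here in the form we need.

Section 2 sets up the model and states the general criterion. Section 3 contains the results under Dobrushin's condition, and Section 4 those for lattice systems beyond it. Sections 5 to 10 contain the proofs.

\section{Definitions, notation and basic results}

Let $V$ be a finite set of sites and $A$ a finite set of at least two colors. Configurations are denoted by $x,y\in A^V$. An \emph{update} $e$ consists of a rate $\lambda_e>0$, two nonempty sets $W_e\subset S_e\subset V$, and a Markov kernel $Q_e$ on $A^V$. The kernel changes only the colors in $W_e$, according to a law which depends only on the colors in $S_e$. A \emph{multicolor system} is given by a finite family $\cE$ of updates. It is the Markov process $(X_t)$ with generator
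\[
Lf=\sum_{e\in\cE}\lambda_e\,(Q_ef-f).
\]
We write $P_t=e^{tL}$ and $\Gamma f=L(f^2)-2fLf$. When there is a unique invariant probability measure $\pi$, we put
\[
d_x(t)=\|P_t(x,\cdot)-\pi\|_{TV},\qquad t_x(\eps)=\inf\{t\ge0:d_x(t)\le\eps\},\qquad t_{\rm mix}(\eps)=\max_x t_x(\eps).
\]

\begin{defin}
The system has \emph{window} $w$ if
\[
t_x(\eps)-t_x(1-\eps)\le w\log(1/\eps)\qquad\text{for all }x\in A^V,\ 0<\eps<1/2 .
\]
A sequence of systems has \emph{cutoff} if $t_{\rm mix}(\eps)/t_{\rm mix}(1-\eps)\to1$ for all $0<\eps<1/2$. It has cutoff \emph{from} a sequence of configurations $x$ if the same holds for $t_x$.
\end{defin}

The inequality defining the window passes to the maximum over $x$. So a bounded window gives cutoff as soon as the mixing time diverges.

Two updates \emph{overlap}, written $e\sim e'$, if $S_e\cap S_{e'}\ne\emptyset$. Put $K_e=\sum_{e'\sim e}\lambda_{e'}$.

\medskip
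\noindent{\bf Overlap condition.} We fix a subfamily $\cE_0\subset\cE$ and a number $K\ge1$ such that $K_e\le K$ for all $e\in\cE_0$, and
\begin{equation}\label{eq:overlap}
\sum_{e\in\cE}\lambda_e(1+K_e)\,Q_e(x,y)\le K\sum_{e\in\cE_0}\lambda_e\,Q_e(x,y)\qquad\text{for all }x\ne y .
\end{equation}
The choice $\cE_0=\cE$, $K=1+\max_eK_e$ is always allowed. We use it everywhere except in Example~\ref{ex:ggl}.

\begin{defin}
A \emph{local coupling} specifies, for each $e,x,x'$, a coupling of $Q_e(x,\cdot)$ and $Q_e(x',\cdot)$. The joint law of the new colors on $W_e$ must depend only on $(x(S_e),x'(S_e))$. Exchanging $x$ and $x'$ must exchange its two components. The new colors must agree when $x(S_e)=x'(S_e)$.
\end{defin}

Performing the updates simultaneously in two copies gives a process $(X_t,X'_t)$. A third copy $X''$ is coupled to $X$ by the same rule, the new colors of $X'$ and $X''$ being conditionally independent, at each update, given those of $X$. Define the disagreement sets
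\[
D_t=\{v:X'_t(v)\ne X_t(v)\},\qquad D'_t=\{v:X''_t(v)\ne X_t(v)\}.
\]
The \emph{collision time} $\tau$ is the first time $t$ at which an update $e$ is performed with $S_e$ meeting both $D_{t-}$ and $D'_{t-}$. If $D_0$ and $D'_0$ are disjoint, they stay disjoint before $\tau$.

Let $m(T)$ be the maximum of $\P(D_T\ne\emptyset)$ over all $e\in\cE_0$ and all initial pairs with $D_0\subset W_e$. For non-overlapping $e,e'\in\cE_0$, let $c_T(e,e')$ be the maximum of
\[
\P(\tau\le T,\ D_T\ne\emptyset,\ D'_T\ne\emptyset)
\]
over all initial triples with $D_0\subset W_e$ and $D'_0\subset W_{e'}$. It is symmetric in $e,e'$. Finally put
\[
c(T)=\max_{e\in\cE_0}\ \sum_{e'\in\cE_0,\ e'\not\sim e}\lambda_{e'}\,c_T(e,e').
\]

\begin{theo}\label{theo:main}
Suppose that, for some local coupling and some $T>0$,
\begin{equation}\label{eq:criterion}
K^3\,(T+1)\,\big(m(T)+c(T)\big)\le10^{-3}.
\end{equation}
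Then, with $T_*=T+1$, for every $x\in A^V$, $t\ge0$ and $f:A^V\to\mathbb R$,
\begin{equation}\label{eq:rho}
\Var_x\big(P_{T_*}f(X_t)\big)\le\tfrac12\Var_x\big(f(X_{t+T_*})\big).
\end{equation}
If the invariant measure is unique, the system has window $6T_*$.
\end{theo}

\begin{rem}
The role of $c(T)$ is illustrated by the majority of many fair bits. Each bit is rarely pivotal, yet the majority is strongly correlated with their sum. The reason is that the bits influence each other's pivotality.
\end{rem}

The next statement provides the divergence of the mixing time. Here $\Lip$ is the Lipschitz constant for the Hamming distance.

\begin{prop}\label{prop:lower}
Consider a sequence of systems with $|V|\to\infty$ and with all $K_e$ and $|S_e|$ uniformly bounded. Suppose that $\Lip(P_tf)\le Ce^{-\gamma t}\Lip(f)$ for all $f$ and $t$, with fixed $C,\gamma>0$. If the initial configurations satisfy
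\begin{equation}\label{eq:far}
\sum_{v\in V}\pi\{y:y(v)\ne x(v)\}\ge b|V|
\end{equation}
for a fixed $b>0$, then $t_x(\eps)\to\infty$ for all $\eps\in(0,1)$. In particular $t_{\rm mix}(\eps)\to\infty$.
\end{prop}

\section{Cutoff under Dobrushin's condition}

A \emph{single-site system} is one in which every $W_e$ consists of one site $v_e$, and $\sum_{e:v_e=v}\lambda_e=1$ for each $v$. Thus each site carries a clock of rate one, and its new color is drawn from a mixture of local laws $p_e(\cdot\,|\,x)$. Define
\[
R_e(u)=\max_{x=x'\text{ off }u}\|p_e(\cdot\,|\,x)-p_e(\cdot\,|\,x')\|_{TV},\qquad R(v,u)=\sum_{e:v_e=v}\lambda_eR_e(u).
\]
If there is one update per site, $R$ is the usual Dobrushin matrix.

\medskip
\noindent{\bf Dobrushin's condition.} For some $\gamma\in(0,1]$,
\begin{equation}\label{eq:dob}
\max_v\sum_uR(v,u)\le1-\gamma\qquad\text{and}\qquad\max_u\sum_vR(v,u)\le1-\gamma .
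\end{equation}
The two requirements coincide for symmetric or translation invariant $R$. We also put
\[
M=\max_u\sum_{e:\,u\in S_e}\lambda_e|S_e| .
\]

\begin{theo}\label{theo:dob}
There is an absolute constant $C$ such that every single-site system satisfying \eqref{eq:dob} has a unique invariant measure and has window
\[
\frac C\gamma\,\log\frac{2KM}{\gamma}.
\]
\end{theo}

\begin{ex}\label{ex:ggl}
The range need not be bounded. On a torus, take the mixture $\sum_{k\ge-1}\lambda(k)p_v^{[k]}$ of Galves, Garcia and L\"ocherbach, with weights not depending on $v$. Here $p_v^{[k]}$ reads the ball $V_v(k)$ of radius $k$, and $p_v^{[-1]}$ reads nothing. Their condition $\sum_{k\ge0}\lambda(k)|V_v(k)|\le1-\gamma$ implies \eqref{eq:dob} and $\lambda(-1)\ge\gamma$. Suppose also that $\sum_k\lambda(k)|V_v(k)|^2$ is bounded, and that $p_v^{[-1]}(a)\ge b>0$ for all $v$ and $a$. Then $M$ is bounded and $K_e\le M|S_e|$. Taking for $\cE_0$ the updates with $k=-1$, we may choose $K=(1+2M)/(\gamma b)$. So the window is bounded.
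\end{ex}

The \emph{Glauber dynamics} of a spin system resamples each site at rate one from its conditional law given the other sites. For colorings, the new color is uniform among those absent from the neighbors. For the hard-core model, a site with no occupied neighbor becomes occupied with probability $\lambda/(1+\lambda)$, and in all other cases it becomes empty. These rules make sense on all of $A^V$.

\begin{cor}\label{cor:graphs}
Fix $\Delta\ge2$, and take any sequence of graphs of maximum degree at most $\Delta$ with $|V|\to\infty$. Consider single-site systems with one update per site, reading only that site and its neighbors. If \eqref{eq:dob} holds with a fixed $\gamma$, there is cutoff with a bounded window.

In particular, for fixed parameters in the following ranges, the Glauber dynamics has a bounded window and has cutoff, both in the worst case and from every sequence of initial configurations:
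\begin{itemize}
\item[(a)] proper $q$-colorings, for $q>2\Delta$;
\item[(b)] the Potts model with weight $\exp(\beta\sum_{uv}\one\{x(u)=x(v)\})$ and any number of colors, for $\Delta\tanh(|\beta|/2)<1$;
\item[(c)] the hard-core model, for $0<\lambda<1/(\Delta-1)$;
\item[(d)] the Ising model with bounded external fields and couplings $|J_{uv}|\le\beta$ of arbitrary signs, for $\Delta\tanh\beta<1$.
\end{itemize}
\end{cor}

For the Ising model the dependence of the window on the degree can be removed.

\begin{cor}\label{cor:ising}
For every $\kappa<1$ there is $w(\kappa)<\infty$ with the following property. On any graph of maximum degree $\Delta$, the Glauber dynamics of the zero-field Ising model with $0\le\beta\le\kappa/\Delta$ has window $w(\kappa)$. Every sequence of such systems with $|V|\to\infty$ has cutoff, with no restriction on the degrees.
\end{cor}

\begin{rem}
Corollary~\ref{cor:ising} is false for $\kappa=1$. Indeed, on the complete graph $\beta=1/\Delta$ lies in the critical window, where there is no cutoff (Ding, Lubetzky and Peres, 2009). Unlike Lubetzky and Sly (2017), we do not identify the time at which the cutoff occurs. For fixed $\Delta$ we also leave open the interval $1/\Delta\le\tanh\beta<1/(\Delta-1)$, in which Mossel and Sly (2013) proved fast mixing.
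\end{rem}

\section{Cutoff on the lattice}

On $\Z^d$, Theorem~\ref{theo:main} applies beyond Dobrushin's condition. A \emph{lattice system} consists of finitely many updates, with finite sets $S_e\subset\Z^d$, together with all their translates. Block updates are allowed. Given a translation invariant local coupling, let
\[
\theta(t)=\sup\P\big(X_t(0)\ne X'_t(0)\big),
\]
where the supremum is over all initial pairs in $A^{\Z^d}$. For large $n$ the same rules define a system on the torus $(\Z/n\Z)^d$.

\begin{theo}\label{theo:lattice}
If $\liminf_{t\to\infty}t^{2d+1}\theta(t)=0$, then the systems on $(\Z/n\Z)^d$ have a unique invariant measure for large $n$, and they have cutoff with a bounded window.
\end{theo}

\begin{cor}\label{cor:attractive}
Take an attractive, translation invariant, finite range spin-flip system on $\{0,1\}^{\Z^d}$. Suppose that it is exponentially ergodic, in the sense that the probabilities of $\{X_t(0)=1\}$ from the two constant configurations differ by $O(e^{-\gamma t})$ for some $\gamma>0$. Then on tori it has cutoff with a bounded window.
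\end{cor}

Reversibility is not assumed here, and nothing needs to be known about the invariant measure.

\section{Proof of Theorem \ref{theo:main}}

We first explain why \eqref{eq:rho} controls the window.

\begin{lem}\label{lem:odds}
Suppose that $\pi$ is unique and that \eqref{eq:rho} holds for some $T_*>0$ and all $x,t,f$. Then the system has window $6T_*$.
\end{lem}

\begin{proof}
Letting $t\to\infty$ shows that \eqref{eq:rho} also holds for the process started from $\pi$. Let $B$ be a fair sign. Start the process from $x$ if $B=1$, and from $\pi$ if $B=-1$. With $\mu_t=P_t(x,\cdot)$ and $0/0=0$, put
\[
\delta(t)=\E\big[\E[B\,|\,X_t]^2\big]=\frac12\sum_y\frac{(\mu_t(y)-\pi(y))^2}{\mu_t(y)+\pi(y)} .
\]
Then $d_x(t)^2\le\delta(t)\le d_x(t)$.

Write $\delta=\delta(t)$, $\delta'=\delta(t+T_*)$ and $f(X_{t+T_*})=\E[B\,|\,X_{t+T_*}]$. This variable has second moment $\delta'$, and its conditional mean given $B$ is $B\delta'$. Applying \eqref{eq:rho} conditionally on $B$ gives
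\[
\E\big[P_{T_*}f(X_t)^2\big]\le\delta'^2+\tfrac12(\delta'-\delta'^2).
\]
Moreover $\delta'=\E\big[\E[B\,|\,X_t]\,P_{T_*}f(X_t)\big]$. By the Cauchy--Schwarz inequality, $\delta'^2\le\delta\,\delta'(1+\delta')/2$. If $\delta<1$, this yields
\[
\frac{\delta'}{1-\delta'}\le\frac12\,\frac{\delta}{1-\delta}.
\]
At time $t_x(1-\eps)$ we have $\delta/(1-\delta)\le1/\eps$. After $\lceil3\log_2(1/\eps)\rceil\le6\log(1/\eps)$ further periods of length $T_*$, we therefore have $d_x^2\le\eps^2$.
\end{proof}

To prove \eqref{eq:rho}, we represent each kernel by a random map. For each pattern on $S_e$, choose independently a new pattern on $W_e$ according to $Q_e$. A \emph{move} $z$ is an update $e$ together with a possible value $\varphi_z:A^V\to A^V$ of this random map. Its rate $r_z$ is $\lambda_e$ times the probability of that value. Moves inherit the relation $\sim$ and the numbers $K_z=K_e$. Moves which do not overlap commute.

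Let $\mathcal Z$ be the set of moves, and $\mathcal Z_0$ the set of those coming from $\cE_0$. With $\nabla_zf=f\circ\varphi_z-f$, we have
\[
Lf=\sum_{z}r_z\nabla_zf,\qquad\Gamma f=\sum_zr_z(\nabla_zf)^2,
\]
and \eqref{eq:overlap} gives
\begin{equation}\label{eq:compare}
\Gamma f+\sum_zr_zK_z(\nabla_zf)^2\le K\sum_{z\in\mathcal Z_0}r_z(\nabla_zf)^2\le K\,\Gamma f .
\end{equation}

Fix $x$ and put $h=1/(100K^2)$. Let $N$ be a Poisson process on $\mathcal Z\times[0,h]$ with intensity $r_z\,ds$. Applying its moves to $x$ in chronological order constructs $(X_s)_{s\le h}$. We write $X_h=Y(N)$. Let $I_z(N)$ be the indicator that no move of $N$ overlaps $z$. Commutation shows that
\begin{equation}\label{eq:insert}
Y(N\cup\{(z,s)\})=\varphi_zY(N)\qquad\text{whenever }I_z(N)=1 .
\end{equation}
For a function $g$ on $A^V$, define
\[
a_z(g)=\E\big[I_z(N)\,\nabla_zg(Y(N))\big],\qquad\|a(g)\|^2=\sum_{z\in\mathcal Z_0}r_za_z(g)^2 .
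\]

\begin{lem}\label{lem:short}
For every $g$,
\[
\Gamma(P_hg)(x)\le2K\|a(g)\|^2+0.06\,P_h(\Gamma g)(x).
\]
\end{lem}

\begin{proof}
Put $g_s=P_{h-s}g$ and $\alpha(s)=\E\,\Gamma g_s(X_s)$. For an ordered pair of moves $(z,z')$, write
\[
u_1=\nabla_zg_s(X_s),\qquad u_2=\nabla_{z'}g_s(X_s),\qquad u_3=\nabla_{z'}g_s(\varphi_zX_s).
\]
Differentiation gives
\[
\alpha'(s)=\E\sum_{z,z'}r_zr_{z'}\big[u_3^2-u_2^2-2u_1(u_3-u_2)\big].
\]
In the sum over non-overlapping pairs, exchanging $z$ and $z'$ allows us to replace $u_3^2-u_2^2$ by $(\nabla_zg_s(\varphi_{z'}X_s))^2-u_1^2$. By commutation, $\nabla_zg_s(\varphi_{z'}X_s)=u_1+u_3-u_2$. The bracket then becomes $(u_3-u_2)^2\ge0$.

For overlapping pairs, we write the bracket as $(u_3-u_1)^2-(u_1-u_2)^2$. By \eqref{eq:compare}, $\sum_{z\sim z'}r_zr_{z'}u_i^2\le K\Gamma g_s(X_s)$ for $i=1,2$. Hence
\begin{equation}\label{eq:BE}
\alpha'(s)\ge J(s)-4K\alpha(s),\qquad J(s)=\E\sum_{z\sim z'}r_zr_{z'}(u_3-u_1)^2 .
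\end{equation}
In particular $\alpha(s)\le e^{4Kh}\alpha(h)$ and $\int_0^hJ\le\alpha(h)+4K\int_0^h\alpha$.

Now fix $z\in\mathcal Z_0$. Let $X^z$ start from $\varphi_zx$ and use the same moves $N$. Let $\sigma$ be the first time of a move overlapping $z$. Before $\sigma$ we have $X^z_s=\varphi_zX_s$. Stopping the martingale $g_s(X^z_s)-g_s(X_s)$ at $\sigma\wedge h$ gives $\nabla_zP_hg(x)=a_z(g)+\rho_z$, where
\[
\rho_z=\int_0^h\E\Big[\one\{\sigma>s\}\sum_{z':\,z'\sim z}r_{z'}(u_3+u_1-u_2)\Big]ds .
\]
Note that $(u_3+u_1-u_2)^2\le2(u_3-u_1)^2+12u_1^2+6u_2^2$. Since $K_z\le K$, the Cauchy--Schwarz inequality and \eqref{eq:BE} yield
\[
\sum_{z\in\mathcal Z_0}r_z\rho_z^2\le Kh\int_0^h(2J+18K\alpha)\,ds\le Kh\,(2+26Khe^{4Kh})\,\alpha(h)\le3Kh\,\alpha(h).
\]
By \eqref{eq:compare}, $\Gamma(P_hg)(x)\le2K\|a(g)\|^2+6K^2h\,\alpha(h)$, which is the claim.
\end{proof}

The next lemma is the central step. An inserted move whose effect has disappeared by time $T$ contributes nothing to $a_z$, and the remaining contributions are almost orthogonal.

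\begin{lem}\label{lem:reveal}
For every $f$,
\[
\|a(P_Tf)\|^2\le2\big(h^{-1}m(T)+c(T)\big)\Var_x\big(f(X_{h+T})\big).
\]
\end{lem}

\begin{proof}
Let $\omega$ denote a trajectory of the system during $[0,T]$, including the times and labels of its updates, and let $\omega_T$ be its final configuration. Let $\psi(\omega,y')$ be the conditional probability, given $\omega$, that the coupled copy started from $y'$ differs from $\omega_T$ at time $T$. Coalesced pairs do not contribute to $P_Tf(y')-P_Tf(y)$, and the coupling is symmetric. Therefore
\begin{equation}\label{eq:sym}
P_Tf(y')-P_Tf(y)=\E_{y'}[f(\omega_T)\psi(\omega,y)]-\E_y[f(\omega_T)\psi(\omega,y')].
\end{equation}
Put also
\[
G(y;y',y'')=\E_y[\psi(\omega,y')\psi(\omega,y'')].
\]
This is $\P(D_T\ne\emptyset,D'_T\ne\emptyset)$ for the triple started from $(y,y',y'')$.

\smallskip
\emph{Step 1: a cancellation.} Take non-overlapping $z,z'\in\mathcal Z_0$, coming from updates $e,e'$. Given $y$, put
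\[
y_{00}=y,\qquad y_{10}=\varphi_zy,\qquad y_{01}=\varphi_{z'}y,\qquad y_{11}=\varphi_z\varphi_{z'}y,
\]
and
\[
\Sigma_{z,z'}(y)=\sum_{i,j\in\{0,1\}}(-1)^{i+j}\,G(y_{ij};y_{1-i,j},y_{i,1-j}).
\]
We claim that
\begin{equation}\label{eq:square}
|\Sigma_{z,z'}(y)|\le2c_T(e,e').
\end{equation}

The four triples in this sum have the same disagreement sets $D\subset W_e$ and $D'\subset W_{e'}$. We let the four configurations evolve together, as follows. Suppose that the set read by an update misses $D'$. On that set, $y_{ij}$ does not depend on $j$. We draw one pair of new patterns from the local coupling of $y_{00}$ and $y_{10}$, and use it for both values of $j$. If the set meets $D'$ but misses $D$, we do the same with the indices exchanged. If it meets both, we stop.

Up to this stopping time, each of the four triples has the law of the triple process of Section 2, and all four keep the same disagreement sets. So the probability of $\{\tau>T,\ D_T\ne\emptyset,\ D'_T\ne\emptyset\}$ is the same for all of them, and it cancels in $\Sigma_{z,z'}(y)$. There remain four numbers in $[0,c_T(e,e')]$, two of each sign. This proves \eqref{eq:square}.

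\smallskip
\emph{Step 2: a dual variable.} We use the Mecke equation (Last and Penrose, 2017, Chapter 4). For a Poisson process with finite intensity $\nu$, it states that
\[
\E\sum_{p\in N}F(p,N)=\int\E\,F(p,N\cup\{p\})\,\nu(dp).
\]
The same holds for sums over ordered pairs of distinct points, with $\nu\otimes\nu$ and two added points.

Write $a_z=a_z(P_Tf)$ for $z\in\mathcal Z_0$, and $a_z=0$ otherwise. Given $N$, let $\omega$ start from $Y(N)$, so that $\omega_T$ has law $P_{h+T}(x,\cdot)$. Define $\Xi=\Xi_+-\Xi_-$ by
\begin{align*}
\Xi_+&=\sum_{p=(z,s)\in N}a_z\,I_z(N\setminus\{p\})\,\psi\big(\omega,Y(N\setminus\{p\})\big),\\
\Xi_-&=h\sum_zr_za_z\,I_z(N)\,\psi\big(\omega,\varphi_zY(N)\big).
\end{align*}
The Mecke equation, \eqref{eq:insert} and \eqref{eq:sym} give
\begin{equation}\label{eq:dual}
\E[f(\omega_T)\,\Xi]=h\|a\|^2,\qquad\E\,\Xi=0,
\end{equation}
where the second identity uses \eqref{eq:sym} for a constant function.

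\smallskip
\emph{Step 3: its second moment.} Expand $\Xi^2$ and apply the Mecke equation to each term. There are three contributions.
\begin{itemize}
\item The diagonal terms of $\Xi_+^2$ contribute at most $h\,m(T)\|a\|^2$, since $\psi^2\le\psi$.
\item Overlapping pairs $(z,z')$ contribute nothing to $\Xi_+\Xi_-$ or to the off-diagonal part of $\Xi_+^2$, because an inserted point makes one of the indicators vanish. Their contribution to $\E\,\Xi_-^2$ is at most
\[
h^2m(T)\sum_{z\sim z'}r_zr_{z'}|a_za_{z'}|\le h^2K\,m(T)\|a\|^2 .
\]
\item For non-overlapping pairs, inserting one move does not change the indicator of the other. By \eqref{eq:insert}, the products $\Xi_+\Xi_+$, $\Xi_+\Xi_-$, $\Xi_-\Xi_+$ and $\Xi_-\Xi_-$ produce the terms $ij=11$, $10$, $01$ and $00$ of $\Sigma_{z,z'}(Y(N))$. Their total is
\[
h^2\sum_{z\not\sim z'}r_zr_{z'}a_za_{z'}\,\E\big[I_z(N)I_{z'}(N)\,\Sigma_{z,z'}(Y(N))\big]\le2h^2c(T)\|a\|^2 .
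\]
Here we used \eqref{eq:square}, the symmetry of $c_T$, and $2|a_za_{z'}|\le a_z^2+a_{z'}^2$.
\end{itemize}
As $Kh\le1$, we obtain $\E\,\Xi^2\le2h\,(m(T)+hc(T))\|a\|^2$. By \eqref{eq:dual}, $h^2\|a\|^4\le\Var(f(\omega_T))\,\E\,\Xi^2$, and the lemma follows.
\end{proof}

We can now finish the proof of the theorem. Put $\Theta=400K^3(m(T)+c(T))$. Lemmas~\ref{lem:short} and~\ref{lem:reveal} give, for all $y$ and $g$,
\begin{equation}\label{eq:point}
\Gamma(P_{T+h}g)(y)\le\Theta\Var_y\big(g(X_{T+h})\big)+0.06\,P_h\big(\Gamma(P_Tg)\big)(y).
\end{equation}
Fix $x,t,f$. For $0\le s\le t+T_*$, let $f_s=P_{t+T_*-s}f$ and $\chi(s)=\E_x\Gamma f_s(X_s)$. Since $\frac d{ds}\E_xf_s(X_s)^2=\chi(s)$, we have
\begin{equation}\label{eq:var}
\E_x\Var\big(f_{s'}(X_{s'})\,\big|\,X_s\big)=\int_s^{s'}\chi\qquad(s\le s').
\end{equation}
For $s\le t$, apply \eqref{eq:point} with $g=f_{s+T+h}$ and $y=X_s$, and take expectations:
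\[
\chi(s)\le\Theta\int_s^{s+T+h}\chi+0.06\,\chi(s+h).
\]
Integrating over $[0,t]$ and using \eqref{eq:criterion}, we get
\[
\int_0^t\chi\le(\Theta T_*+0.06)\int_0^{t+T_*}\chi\le\frac12\int_0^{t+T_*}\chi .
\]
By \eqref{eq:var} this is \eqref{eq:rho}. Lemma~\ref{lem:odds} gives the window. \hfill$\square$

\section{Proof of Proposition \ref{prop:lower}}

The Lipschitz bound implies that $\pi$ is unique. Let $K$ bound all the $K_e$. The updates with $v\in S_e$ overlap each other, so their total rate is at most $K$. Hence $\Gamma F\le C'|V|\Lip(F)^2$ for every $F$. By \eqref{eq:var},
\begin{equation}\label{eq:conc}
\Var_x(F(X_t))\le C''|V|\Lip(F)^2,
\end{equation}
and letting $t\to\infty$ gives the same bound under $\pi$.

Let $f_v(y)=\one\{y(v)=x(v)\}$ and $g_v(t)=P_tf_v(x)-\pi(f_v)$. Expand $L^kf_v$ as a sum over sequences of $k$ updates. A term vanishes unless the first update has $v\in S_e$ and each later one overlaps an earlier one. Hence $\|L^kf_v\|_\infty\le(2K)^kk!$.

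So $g_v$ belongs to the class $\mathcal G$ of smooth functions on $[0,\infty)$ with $|g^{(k)}|\le(2K)^kk!$ for all $k\ge0$. This class is compact for locally uniform convergence, and its members are real analytic. Consequently, for every $t_0$,
\[
\inf\Big\{\int_{t_0}^{t_0+1}|g|\ :\ g\in\mathcal G,\ g(0)\ge b/2\Big\}>0 .
\]
By \eqref{eq:far}, at least $b|V|/2$ sites have $g_v(0)\ge b/2$. Thus $\sum_v|g_v(t)|\ge b'|V|$ for some $t\in[t_0,t_0+1]$, where $b'>0$ depends only on $b$, $K$ and $t_0$.

The function $F=\sum_v{\rm sign}(g_v(t))f_v$ is $1$-Lipschitz, and its means under $P_t(x,\cdot)$ and $\pi$ differ by at least $b'|V|$. By \eqref{eq:conc} and Chebyshev's inequality, $d_x(t_0)\ge d_x(t)\to1$. As $t_0$ is arbitrary, $t_x(\eps)\to\infty$. Finally, \eqref{eq:far} holds with $b=1/2$ if each $x(v)$ is a least likely color at $v$. \hfill$\square$

\section{The black and white disagreement process}

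Consider a single-site system satisfying \eqref{eq:dob}. At an update $e$ we use the maximal coupling of $p_e(\cdot\,|\,x)$ and $p_e(\cdot\,|\,x')$, with the two excess parts coupled independently. This is a local coupling. If the disagreement set is $D$, the triangle inequality shows that the new colors differ with probability at most
\[
q_e(D)=\min\Big(1,\sum_{u\in D}R_e(u)\Big).
\]

We now forget the colors. Let $(Z_t)$ be the following process on subsets of $V$. At rate $\lambda_e$, the site $v_e$ is put in $Z$ with probability $q_e(Z)$, and is removed otherwise. Call this kernel $U_e$, and call the semigroup $\mathcal U_t$. Since $q_e$ is increasing, both preserve increasing functions.

Let $H_t=e^{t(R-{\rm Id})}$. This is the transition function of the backward sketch, which here is a single walker. At rate one it either jumps from $v$ to $u$, with probability $R(v,u)$, or is killed. By \eqref{eq:dob},
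\begin{equation}\label{eq:H}
\sum_uH_t(v,u)\le e^{-\gamma t},\qquad\sum_vH_t(v,u)\le e^{-\gamma t}.
\end{equation}

\begin{lem}\label{lem:moments}
We have $\P(v\in Z_t)\le\sum_{u\in Z_0}H_t(v,u)$, and hence $\E|Z_t|\le e^{-\gamma t}|Z_0|$. If $|Z_0|=1$, then
\[
\int_0^\infty\E|Z_t|^2\,dt\le\frac3{2\gamma^2}.
\]
\end{lem}

\begin{proof}
The vector $\rho_t(v)=\P(v\in Z_t)$ satisfies $\rho_t'\le(R-{\rm Id})\rho_t$. Since $R$ has nonnegative entries, $\rho_t\le H_t\rho_0$.

The process $|Z_t|$ has jumps $\pm1$, drift at most $-\gamma|Z_t|$, and total jump rate at most $2|Z_t|$. So
\[
\frac d{dt}\E|Z_t|^2\le-2\gamma\,\E|Z_t|^2+2\,\E|Z_t| .
\]
If $|Z_0|=1$, integration gives $2\gamma\int_0^\infty\E|Z_t|^2dt\le1+2/\gamma\le3/\gamma$.
\end{proof}

Before they collide, the two disagreement sets can be compared with independent copies of $Z$.

\begin{lem}\label{lem:product}
Let $\Phi,\Psi$ be nonnegative increasing functions of sets. For any initial triple with $D_0\cap D'_0=\emptyset$,
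\[
\E\big[\Phi(D_t)\Psi(D'_t);\ \tau>t\big]\le\mathcal U_t\Phi(D_0)\;\mathcal U_t\Psi(D'_0).
\]
\end{lem}

\begin{proof}
Kill the triple at time $\tau$, giving the product the value $0$ from then on. Below, $\Phi$ and $U_e\Phi$ are evaluated at $D$, while $\Psi$ and $U_e\Psi$ are evaluated at $D'$. We claim that the expected change of $\Phi\Psi$ at an update $e$ is at most
\begin{equation}\label{eq:onestep}
(U_e\Phi-\Phi)\Psi+\Phi(U_e\Psi-\Psi).
\end{equation}

If $S_e$ misses $D'$, then $D'$ is unchanged and $U_e\Psi=\Psi$, while the expected new value of $\Phi$ is at most $U_e\Phi$. The case where $S_e$ misses $D$ is symmetric. If $S_e$ meets both sets, the change is $-\Phi\Psi$. As the sets are disjoint, we may suppose that $v_e\notin D$. Then $U_e\Phi\ge\Phi$, so \eqref{eq:onestep} is at least $-\Phi\Psi$. The claim follows.

Applied to $\mathcal U_{t-s}\Phi$ and $\mathcal U_{t-s}\Psi$, it shows that $\E[\mathcal U_{t-s}\Phi(D_s)\,\mathcal U_{t-s}\Psi(D'_s);\tau>s]$ is nonincreasing in $s\in[0,t]$.
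\end{proof}

\section{Proof of Theorem \ref{theo:dob}}

Taking $D'_0=\emptyset$ and $\Psi=1$ in Lemma~\ref{lem:product}, and using Lemma~\ref{lem:moments}, we get
\begin{equation}\label{eq:contract}
\E|D_t|\le e^{-\gamma t}|D_0| .
\end{equation}
So $\pi$ is unique, $\Lip(P_tf)\le e^{-\gamma t}\Lip(f)$, and $m(T)\le e^{-\gamma T}$.

To bound $c(T)$, take non-overlapping $e_1,e_2\in\cE_0$ and an initial triple with $D_0\subset\{v_{e_1}\}$ and $D'_0\subset\{v_{e_2}\}$. Suppose that the collision occurs at time $s$. Then $|D_s|\le|D_{s-}|+1\le2|D_{s-}|$. By \eqref{eq:contract}, the conditional probability of $D_T\ne\emptyset$ is at most $2|D_{s-}|e^{-\gamma(T-s)}$. Therefore
\[
\P(\tau\le T,D_T\ne\emptyset)\le2\int_0^Te^{-\gamma(T-s)}\sum_{e\in\cE}\lambda_e\,\E\big[\Phi_e(D_s)\,|S_e\cap D'_s|;\ \tau>s\big]\,ds,
\]
where $\Phi_e(D)=|D|\,\one\{S_e\cap D\ne\emptyset\}$. Start $Z$ from $\{v_{e_1}\}$. By Lemmas~\ref{lem:product} and~\ref{lem:moments}, the last expectation is at most
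\[
\E\,\Phi_e(Z_s)\sum_{u\in S_e}H_s(u,v_{e_2}).
\]
This does not depend on the initial colors, so we obtain a bound on $c_T(e_1,e_2)$.

Multiply by $\lambda_{e_2}$ and sum over $e_2$. By \eqref{eq:H}, $\sum_{e_2}\lambda_{e_2}H_s(u,v_{e_2})\le e^{-\gamma s}$. By the definition of $M$, $\sum_e\lambda_e|S_e|\Phi_e(Z)\le M|Z|^2$. Hence
\[
c(T)\le2Me^{-\gamma T}\max_{|Z_0|=1}\int_0^T\E|Z_s|^2\,ds\le3M\gamma^{-2}e^{-\gamma T}.
\]
Since $M\ge1$, the left side of \eqref{eq:criterion} is at most $4K^3M\gamma^{-2}(T+1)e^{-\gamma T}$. This is below $10^{-3}$ for $T=C_0\gamma^{-1}\log(2KM/\gamma)$, with $C_0$ a large absolute constant. Theorem~\ref{theo:main} applies. \hfill$\square$

\section{Proof of Theorem \ref{theo:lattice}}

Take $\cE_0=\cE$. Then $K$ and the diameters of the sets $S_e$ are bounded in $n$. Constants below depend on the lattice system, but not on $n$ or on $T\ge1$.

Call \emph{chain} a sequence of updates performed at increasing times in $[0,T]$, each overlapping the next. Consider the chains of length $k$ whose first element overlaps a given update. Their expected number is at most
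\begin{equation}\label{eq:chain}
\frac{(KT)^k}{k!}\le e^{-k}\qquad\text{for }k\ge8KT .
\end{equation}
The same holds with the last element in place of the first.

The backward sketch of $v$ is the union of the chains whose last update has $v\in S_e$. The pair $(X_T(v),X'_T(v))$ is determined by the updates of this sketch, with their random choices, and by the initial colors at $v$ and at the sites they read. For fixed $T$, by \eqref{eq:chain}, the sketch stays within distance $n/4$ of $v$ with probability tending to one. Thus $\P(v\in D_T)\le\theta(T)+o(1)$ as $n\to\infty$, uniformly in the initial pair.

Disagreements spread only along chains. So there is a constant $C_1$ such that, if $D_0\subset W_e$ and $r\ge C_1T$, the set $D$ reaches distance $r$ from $W_e$ by time $T$ with probability at most $e^{-r/C_1}$. Summing separately over near and distant sites gives
\[
\P(D_T\ne\emptyset)\le\E|D_T|\le CT^d\big(\theta(T)+e^{-T}+o(1)\big).
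\]
The same estimate holds whenever $|D_0|=1$.

We always have $c_T(e,e')\le m(T)$. If $W_e$ and $W_{e'}$ are at distance $r$, a collision requires one of the two disagreement sets to travel a distance $r/2-C$. Splitting the sum over $e'$ in the same way, we get $c(T)\le CT^d(m(T)+e^{-T})$. Altogether,
\[
\limsup_{n\to\infty}K^3(T+1)\big(m(T)+c(T)\big)\le CT^{2d+1}\big(\theta(T)+e^{-T}\big).
\]

By the hypothesis, we can fix $T$ so that, for all large $n$, \eqref{eq:criterion} holds and $\E|D_T|\le1/2$ whenever $|D_0|=1$. Then $\Lip(P_Tf)\le\frac12\Lip(f)$. By \eqref{eq:chain}, $\Lip(P_tf)\le C_T\Lip(f)$ for $t\le T$. So Lipschitz constants decay exponentially, uniformly in $n$, and $\pi$ is unique. Theorem~\ref{theo:main} bounds the window, and Proposition~\ref{prop:lower} shows that the mixing time diverges. \hfill$\square$

\section{Proofs of Corollaries \ref{cor:graphs}, \ref{cor:ising} and \ref{cor:attractive}}

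\begin{proof}[Proof of Corollary \ref{cor:graphs}]
Here $M\le(\Delta+1)^2$, and we may take $K=1+(\Delta+1)^2$. Theorem~\ref{theo:dob}, \eqref{eq:contract} and Proposition~\ref{prop:lower} give the first assertion.

In the four examples, $R(v,u)$ vanishes unless $u$ and $v$ are neighbors. In case (a), changing one neighbor adds at most one available color and removes at most one. At least $q-\Delta$ colors are available, so $R(v,u)\le1/(q-\Delta)$. In case (c), $R(v,u)\le\lambda/(1+\lambda)$.

For (b) and (d), suppose that the largest and smallest values of the ratio of two probability vectors differ by a factor of at most $e^{4b}$. Then the odds of any event differ by at most this factor, so the total variation distance is at most $\tanh b$. Changing one neighbor gives $b=|\beta|/2$ in (b), and $b=\beta$ in (d).

Thus \eqref{eq:dob} holds in each case. In each case, moreover, the probability under $\pi$ of any given color at any given site is bounded away from one. So \eqref{eq:far} holds for every $x$.
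\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ising}]
Put $\gamma=1-\kappa$. We have $R(v,u)\le\beta$ on edges, so \eqref{eq:dob} holds. If $\beta>\gamma/10$, then $\Delta<10/\gamma$, and Theorem~\ref{theo:dob} bounds the window in terms of $\kappa$.

Suppose then that $\beta\le\gamma/10$. Let $\partial_vf(x)$ be the value of $f$ with spin $+1$ at $v$ minus its value with spin $-1$, and let $x^v$ be $x$ flipped at $v$. Let $p_u(x)$ be the probability that an update at $u$ gives $+1$, and let $k_u(x)$ be the flip rate at $u$. Then $1\ge k_u\ge(1-\tanh1)/2>1/10$. From $Lf=\sum_u(p_u-\one\{x(u)=1\})\partial_uf$ we get
\[
\partial_vLf(x)=L\partial_vf(x)-\partial_vf(x)+\sum_u\partial_vp_u(x)\,\partial_uf(x^v).
\]
With $|\partial f|^2=\sum_v(\partial_vf)^2$, it follows that
\begin{align*}
L|\partial f|^2-2\sum_v\partial_vf\,\partial_vLf
={}&\sum_{u,v}k_u(\partial_u\partial_vf)^2+2|\partial f|^2\\
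&-2\sum_{u,v}\partial_vf\,\partial_vp_u\,\big(\partial_uf-x(v)\,\partial_u\partial_vf\big).
\end{align*}
We use $|\partial_vp_u|\le R(u,v)$ and
\[
2|\partial_vf\,\partial_vp_u\,\partial_u\partial_vf|\le k_u(\partial_u\partial_vf)^2+10\,R(u,v)^2(\partial_vf)^2 .
\]
The right side of the preceding identity is then at least $(2-2\kappa-10\beta^2\Delta)|\partial f|^2\ge\gamma|\partial f|^2$. Differentiating $P_s|\partial P_{T-s}f|^2$ in $s$ yields $|\partial P_Tf|^2\le e^{-\gamma T}P_T|\partial f|^2$. Since $\Gamma f=\sum_uk_u(\partial_uf)^2$, we obtain
\[
\Gamma(P_Tf)\le10e^{-\gamma T}P_T\Gamma f .
\]
Take $T_*=\gamma^{-1}\log20$. In the notation of \eqref{eq:var}, $\chi(s)\le\frac12\chi(s+T_*)$. This implies \eqref{eq:rho}, and Lemma~\ref{lem:odds} bounds the window.

It remains to show that the mixing time diverges, in both cases. Under $\pi$ the spin at $v$ has mean zero and variance one, and its Dirichlet form is at most one. By reversibility and Jensen's inequality for the spectral measure, $\E_\pi[X_0(v)X_t(v)]\ge e^{-t}$. So for some $x$, the function $F(y)=\sum_vx(v)y(v)$ satisfies $P_tF(x)\ge|V|e^{-t}$, whereas $\pi(F)=0$. By \eqref{eq:var} and \eqref{eq:contract}, its variance under both laws is at most $2|V|/\gamma$. Chebyshev's inequality gives $t_{\rm mix}(1-\eps)\ge\frac12\log|V|-C(\kappa,\eps)$.
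\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:attractive}]
Rescale time so that all flip rates are at most $1/2$. The system then updates each site $v$ at rate one, giving it color $1$ with a probability $p_v(x)$ which is increasing in $x$. Couple all copies by comparing $p_v(x)$ with a common uniform variable. This is a local coupling which preserves the order. Any two copies lie between those started from the constant configurations, so $\theta(t)$ decays exponentially. Theorem~\ref{theo:lattice} applies.
\end{proof}

\end{document}
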